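\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amsfonts,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\finishproof}{\hfill $\Box$ \vspace{3mm}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\te}{\theta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{On the Spectral Rigidity of Ellipsoids\\ and Liouville Billiard Tables}
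\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that every ellipsoid in $\R^n$ with distinct semi-axes is spectrally rigid among smooth domains having its symmetries: a continuous Dirichlet or Neumann isospectral deformation is constant. The same holds for every analytic Liouville billiard table of classical type, in any dimension, even if a Robin function varies together with the boundary. For smooth deformations in dimension $n\ge3$, only infinitesimal rigidity was known, and only for $n=3$. The proof combines a stable inversion of the Radon transform with quasi-modes whose frequency is adapted to the size of the deformation.
\end{abstract}

\section{Introduction}

The subject of this article is the spectral rigidity of completely integrable billiard tables, and first of all of the ellipsoid. A billiard table will be a compact connected domain $X$ with smooth boundary $\Gamma$ in a Riemannian manifold $(\tilde X,g)$ of dimension $n\ge2$. A {\em deformation} of $X$ is a family $X_t=\psi_t(X)$, $t\in[0,1]$, where the embeddings $\psi_t:X\to\tilde X$ depend continuously on $t$ in the $C^\infty$ topology and $\psi_0={\rm id}$. No differentiability in $t$ is required.

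Let $\Delta_t$ be the positive Laplace--Beltrami operator in $X_t$. On $\Gamma_t:=\p X_t$ we impose either the Dirichlet condition for all $t$, or the Robin condition
\[
\frac{\p u}{\p n_g}=K_t\,u
\]
for all $t$. Here $n_g$ is the inward unit normal and $t\mapsto K_t\circ\psi_t\in C^\infty(\Gamma,\R)$ is continuous. The Neumann condition is the case $K_t=0$. The deformation is {\em isospectral} if $\Spec\Delta_t$ does not depend on $t$. Denote by $G\cong(\Z/2\Z)^n$ the group generated by the reflections in the coordinate hyperplanes of $\R^n$.

\vspace{0.3cm}
\noindent{\large\bf Problem A.} Can an ellipsoid be deformed isospectrally through smooth domains that keep its symmetries?
\vspace{0.3cm}

Hezari and Zelditch \cite{HZ2} proved that the ellipse is {\em infinitesimally} rigid in this class: the velocity at $t=0$ of a $C^1$ isospectral deformation vanishes. Popov and Topalov \cite{PT4} obtained the same conclusion for the ellipsoid in $\R^3$, using the injectivity of the Radon transform proved in \cite{PT}. Both papers stress that this falls short of rigidity. The deformation may be flat at $t=0$, or not differentiable, and the argument cannot be repeated at $t>0$, where the table is not known to be integrable.

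In the plane much more is now known. Ellipses of small eccentricity are determined by their spectrum \cite{HZ3}, almost every ellipse is locally determined \cite{Ko}, and length-spectral rigidity holds in symmetric classes near the circle \cite{DKW} and near an ellipse \cite{FKS}. For $n\ge 3$, Hezari and Zelditch \cite{HZ1} determine $G$-invariant domains by their spectrum within a class of {\em analytic} domains satisfying non-degeneracy conditions. We know of no earlier result that excludes symmetric smooth isospectral deformations of a triaxial ellipsoid. Our first theorem answers Problem A in every dimension and with no restriction on the eccentricities.

\begin{Th}\label{Th:ellipsoid}
Let $X=\{x\in\R^n:\sum x_j^2/a_j\le1\}$, where $n\ge2$ and $a_1>\dots>a_n>0$. Let $X_t$ be a deformation of $X$ through $G$-invariant smooth domains which is isospectral for the Dirichlet, or for the Neumann, condition. Then $X_t=X$ for all $t$.
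\end{Th}

The ellipsoid belongs to the class of analytic Liouville billiard tables (L.B.T.s) of classical type of \cite{PT2,PT}, which is recalled in Sect.~\ref{sec:LBT}. This class also contains the ellipsoidal tables on the sphere and in hyperbolic space, and $G$ acts by isometries on each of its members. The first of the next two questions is posed in \cite[Problem V]{PT4}.

\vspace{0.3cm}
\noindent{\large\bf Problem B.} Are Liouville billiard tables of classical type spectrally rigid? Can a motion of the boundary be compensated by a change of the Robin function?
\vspace{0.3cm}

We shall work under weak forms of symmetry and of isospectrality.
\begin{enumerate}
\item[(S)] {\em There are no $t\in[0,1]$, $x\in\Gamma$ and $\gamma\in G$ such that $x\in{\rm int}\,X_t$ and $\gamma x\notin X_t$.}
\item[(H)] {\em There is $\beta>0$ with the following property. For any $\eta>0$, each interval of length $\eta$ lying far enough to the right contains a point $\lambda$ such that $\dist(\lambda,\Spec\Delta_t)\ge\lambda^{-\beta}$ for all $t\in[0,1]$.}
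\end{enumerate}
Condition (S) says that mirror points of the boundary do not move in opposite directions. It holds if the $X_t$ are $G$-invariant. It also holds for any deformation of the ellipsoid that takes place within one open orthant. By Weyl's law an isospectral deformation satisfies (H) with $\beta=n/2+1$. The weak isospectral condition (H$_1$)--(H$_2$) of \cite{PT,PT3} implies (H) as well.

\begin{Th}\label{Th:main}
Let $X$ be an analytic L.B.T.\ of classical type of dimension $n\ge2$. If a deformation of $X$ satisfies {\rm (S)} and {\rm (H)}, with the Dirichlet condition or with any continuous family of Robin functions $K_t$, then $X_t=X$ for all $t$.
\end{Th}

\begin{Th}\label{Th:Robin}
In the Robin case of Theorem \ref{Th:main}, the average of $K_t$ over $G$ does not depend on $t$. If moreover the deformation is isospectral and $K_0$ is $G$-invariant, then $K_t=K_0$ for all $t$.
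\end{Th}

For $n=3$ and a fixed boundary, the first assertion of Theorem \ref{Th:Robin} corresponds to \cite[Theorem 3]{PT}, where $\Gamma$ is required to carry a non-periodic geodesic. That hypothesis is not needed here.

Some hypothesis like (S) is necessary for the conclusion $X_t=X$, because of rigid motions. We do not prove that all isospectral deformations violating (S) are rigid motions. For such deformations we show only that the symmetric part of the displacement is of higher order than the displacement itself (Proposition \ref{Prop:sym}). Nor do we treat ellipsoids with equal semi-axes, or isospectral domains that are not joined to $X$ by an isospectral path.

The proof of Theorem \ref{Th:main} goes as follows. We use the invariant tori of $X$ that surround the bouncing ball orbit along the shortest axis. They project to an increasing family of boxes $F_\rho$, $0<\rho<1$, which exhausts a dense part of $\Gamma$. Let $f_t$ be the displacement of the boundary and let $\ep$ be its size in $C^M(F_\rho)$. We construct quasi-modes of frequency $k\approx\ep^{-2/3}$ which feel the boundary only over $F_\rho$. As in \cite{PT3}, a quasi-eigenvalue cannot cross a gap of the spectrum. This makes the Radon transform of $f_t$ of size $\ep^{1+c}$ for some $c>0$. We then invert the Radon transform with a finite loss of derivatives, {\em without leaving} $F_\rho$. Interpolation, used as in \cite{SU}, gives $\ep\le C\ep^{1+c'}$, and hence $\ep=0$ by continuity in $t$. Each box is treated separately, so no uniformity near the singular tori is needed. No invariant tori of the deformed tables are used.

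The construction of the quasi-modes requires an answer to one more question.

\vspace{0.3cm}
\noindent{\large\bf Problem C.} Can the frequencies of these tori satisfy a linear relation identically?
\vspace{0.3cm}

Theorem \ref{Th:frequencies} shows that this never happens for an analytic L.B.T.\ of classical type. For ellipsoids it follows also from the work of Dragovi\'c and Radnovi\'c \cite{DR} on the frequency map.

Sect.~\ref{sec:LBT} describes the tables and the Radon transform, which is inverted in Sect.~\ref{sec:Radon}. Problem C is treated in Sect.~\ref{sec:frequencies}. The quasi-modes are constructed in Sect.~\ref{sec:quasimodes}, and the three theorems are proved in Sect.~\ref{sec:proofs}. The Appendix contains the one-dimensional asymptotics that we need.

\section{Liouville billiard tables}\label{sec:LBT}

\subsection{Separating coordinates}
Put $d:=n-1$. Let $A$ be a real analytic function on an open interval containing $[0,a_1]$, whose only zeros are the simple zeros $a_1>\dots>a_n>0$. Define even functions $\varphi_1,\dots,\varphi_n$ by
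\begin{equation}\label{e:phi}
|\te_i|=\int_{\varphi_i(\te_i)}^{a_i}\frac{dz}{2\sqrt{|A(z)|}}\,.
\end{equation}
Each $\varphi_i$ is analytic, decreases with $|\te_i|$, and has a non-degenerate maximum $a_i$ at $0$. Define $w_i>0$ $(i\le d)$ and $N>0$ by $\varphi_i(w_i)=a_{i+1}$ and $\varphi_n(N)=0$. Set $F:=\prod_{i\le d}(-w_i,w_i)$ and write $\te=(s,r)$, where $s\in F$ and $r=\te_n$.

\begin{Def}\label{Def:LBT}
We call $X$ an {\em analytic L.B.T.\ of classical type} if $G$ acts by isometries on a neighborhood of $X$, preserving $X$, and there is an open set $U\subset\tilde X$ with coordinates $\te\in F\times(-N',N')$, $N'>N$, such that:
\begin{itemize}
\item[$(A_1)$] in $U$ we have $g=\sum_{i=1}^n\Pi_i\,d\te_i^2$, where $\Pi_i:=\prod_{j\ne i}|\varphi_i-\varphi_j|$, and $G$ acts by changing the signs of the $\te_i$;
\item[$(A_2)$] $X\cap U=\{|r|\le N\}$, and $\Gamma\cap U$ is dense in $\Gamma$;
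\item[$(A_3)$] $|r|$ extends to a smooth function without critical points near $\Gamma$.
\end{itemize}
\end{Def}

\begin{Remark}{\rm
The analytic tables of classical type in \cite[Sect.~3]{PT} are of this form, the critical points of the $\varphi_i$ being non-degenerate as in Sect.~3.3 there. One takes the interior of a fundamental domain of the branched covering, centers $\te_i$ at a maximum of $\varphi_i$, and adds a constant to all the $\varphi_i$. The compatibility conditions of \cite{PT} say that the functions $\pm(\varphi_i')^2/4$, expressed in terms of $z=\varphi_i$, are restrictions of one analytic function $A$. Convexity of the boundary gives $A(0)\ne0$.}
\end{Remark}

Let $V_i:=\prod_{j<l,\ j,l\ne i}(\varphi_j-\varphi_l)$, where $1\le j,l\le n$. Then $\sqrt{\det g}=\Pi_iV_i$, and $V_i$ does not depend on $\te_i$. Hence $\Delta=-\sum\Pi_i^{-1}\p_{\te_i}^2$. If $P$ is a polynomial of degree $d$ with leading coefficient $k^2$, Lagrange interpolation gives $\sum_i(-1)^{i-1}P(\varphi_i)/\Pi_i=k^2$. Therefore
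\begin{equation}\label{e:separation}
y_i''+(-1)^{i-1}P(\varphi_i)\,y_i=0\quad(1\le i\le n)\qquad\Longrightarrow\qquad(\Delta-k^2)\prod_{i=1}^ny_i(\te_i)=0 .
\end{equation}

\subsection{Ellipsoidal billiard tables}\label{subsec:ellipsoid}
Take $A(z)=\prod_j(z-a_j)$. Jacobi's coordinates $z_1\ge\dots\ge z_n$ are the roots of $\sum x_j^2/(a_j-z)=1$. They satisfy
\[
x_j^2=\frac{\prod_i(a_j-z_i)}{\prod_{l\ne j}(a_j-a_l)}\,,\qquad
\sum_j dx_j^2=\sum_i\frac{\prod_{j\ne i}|z_i-z_j|}{4|A(z_i)|}\,dz_i^2 .
\]
Put $z_i=\varphi_i(\te_i)$ and ${\rm sign}\,\te_i={\rm sign}\,x_i$. For $s\in F$, each $x_j$ is then $\te_j$ times a positive smooth function. The chart covers all points of $X=\{z_n\ge0\}$ outside the coordinate hyperplanes, and $z_n$ is a smooth defining function of $\Gamma$. Thus the ellipsoid satisfies Definition \ref{Def:LBT}. The $r$-axis is its shortest axis.

\subsection{Invariant tori and Radon transform}
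For $\ka\in\cK:=\prod_{i\le d}(a_{i+1},a_i]$ set
\[
P_\ka(z):=\prod_{l=1}^d(z-\ka_l),\qquad q_i(\te_i;\ka):=(-1)^{i-1}P_\ka(\varphi_i(\te_i)).
\]
For $i\le d$, the function $q_i$ is $\varphi_i-\ka_i$ times a positive factor, while $q_n>0$. The equations $p_i^2=q_i$ for the momenta define an invariant set of the billiard flow. For $n=3$ this is case (D) of \cite[Sect.~3.3]{PT}. It lies over the box $\{\varphi_i\ge\ka_i,\ i\le d\}$ in each of the faces $r=\pm N$.

A function $f$ on $\Gamma$ restricts to a pair of functions of $s\in F$, one for each face, and norms will refer to both. Its average $f^G$ over $G$ is a single function, even in each $s_i$. Put $V:=V_n=\prod_{j<l\le d}(\varphi_j-\varphi_l)$. The {\em Radon transform} of $f$ is its mean value with respect to the Leray form,
\begin{equation}\label{e:Radon}
\cR_f(\ka):=\frac1{\mu(\ka)}\int_{\{\varphi_i>\ka_i,\ i\le d\}}\frac{f^G\,V\,ds}{\sqrt{q_1\cdots q_d}}\,,
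\end{equation}
where $\mu(\ka)$ is chosen so that $\cR_1=1$. For $0<\rho<1$ let
\[
F_\rho:=\prod_{i\le d}[-\rho w_i,\rho w_i],\qquad c_i:=\varphi_i(\rho w_i)>a_{i+1},\qquad\cK_\rho:=\prod_{i\le d}[c_i,a_i].
\]
The restriction of $\cR_f$ to $\cK_\rho$ involves only the values of $f$ on $F_\rho$. The function $\mu$ is bounded on $\cK_\rho$.

\section{Stability of the Radon transform}\label{sec:Radon}

\begin{Theorem}\label{Th:Radon}
For each $\rho\in(0,1)$ there is $C$ such that, for any $f\in C^1(F_\rho)$ which is even in each variable and any $0<\de<1$,
\[
\|f\|^2_{L^2(F_\rho)}\le C\de^{-d}\,\|f\|_{C^0(F_\rho)}\,\|\cR_f\|_{L^1(\cK_\rho)}+C\de^{1/2}\|f\|_{C^1(F_\rho)}^2 .
\]
\end{Theorem}

We shall identify the adjoint of $\cR$ with a Riesz integral of order $1/2$ on the space ${\rm Sym}_d$ of real symmetric $d\times d$ matrices,
\[
\cJ H(Z):=\int_{\R^d}H(Z-\xi\xi^T)\,d\xi .
\]
Such integrals go back to G\aa rding \cite{Ga}, and the link between confocal quadrics and perturbations of low rank to Moser \cite{Mo}. The next two lemmas are classical. A function on ${\rm Sym}_d$ which is invariant under orthogonal conjugation will be identified with a function of the decreasingly ordered eigenvalues.

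\begin{Lemma}\label{Lem:rank-one}
Let $H$ be invariant and let $Z$ have the eigenvalues $z_1>\dots>z_d$. Then
\[
\cJ H(Z)=\int_{z_1>\ka_1>z_2>\dots>z_d>\ka_d}H(\ka)\,\frac{\prod_{j<l}(\ka_j-\ka_l)}{\prod_{i,l}|z_i-\ka_l|^{1/2}}\,d\ka .
\]
\end{Lemma}
{\em Proof.} We may take $Z$ diagonal. The eigenvalues $\ka_l$ of $Z-\xi\xi^T$ are determined by $\prod_l(z-\ka_l)=\prod_i(z-z_i)\big(1+\sum_i\xi_i^2/(z-z_i)\big)$, that is, by
\[
\xi_i^2=\prod_l(z_i-\ka_l)\Big/\prod_{j\ne i}(z_i-z_j).
\]
This is a bijection between each of the $2^d$ open orthants and the interlacing region. We have $\p\xi_i/\p\ka_l=-\xi_i/(2(z_i-\ka_l))$. By Cauchy's determinant formula, the Jacobian has the absolute value $2^{-d}\prod_{j<l}(\ka_j-\ka_l)\prod_{i,l}|z_i-\ka_l|^{-1/2}$.
\finishproof

Let $\det\p$ be the determinant of the matrix of operators $\frac12(1+\de_{ij})\,\p/\p Z_{ij}$. It has order $d$ and commutes with orthogonal conjugation.

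\begin{Lemma}\label{Lem:inverse}
If $\psi\in C_c^\infty({\rm Sym}_d)$, then $\cJ\cJ(\det\p)\psi=\pi^d\psi$.
\end{Lemma}
{\em Proof.} Both sides have at most polynomial growth and are supported in a translate of the cone of non-negative matrices. Apply the Laplace transform $\int e^{-{\rm tr}(SZ)}(\cdot)\,dZ$, $S>0$. It turns $\cJ$ into multiplication by $\int e^{-\xi^TS\xi}d\xi=\pi^{d/2}(\det S)^{-1/2}$, and $\det\p$ into multiplication by $\det S$.
\finishproof

\noindent{\em Proof of Theorem \ref{Th:Radon}.}
Write $f(s)=\hat f(z)$, where $z_i=\varphi_i(s_i)$. On $\cK_\rho$ the function $\hat f$ is H\"older continuous with exponent $1/2$ and constant $O(\|f\|_{C^1})$. Extend it to $\R^d$ by the nearest point projection and mollify it at scale $\de$. Then multiply it by a cut-off equal to $1$ on $\prod[c_i+\de,a_i]$ and supported in $\prod[c_i,a_i+c]$. Here $c>0$ is fixed and so small that these last intervals are disjoint. We obtain a smooth function $\psi$ with
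\begin{equation}\label{e:psi}
\|\psi\|_{C^d}\le C\de^{-d}\|f\|_{C^0},\qquad\int_{F_\rho}|\psi(z(s))-f(s)|\,ds\le C\de^{1/2}\|f\|_{C^1}.
\end{equation}
Simple eigenvalues depend smoothly on the matrix. So $\psi$ is an invariant function in $C_c^\infty({\rm Sym}_d)$, with the same $C^d$ bound.

Let ${\mathcal C}$ be the set of matrices whose $i$-th eigenvalue is at least $c_i$ for every $i$. It contains ${\rm supp}\,\psi$. By the min-max principle, $Z-\xi\xi^T\in{\mathcal C}$ implies $Z\in{\mathcal C}$. It also implies $|\xi|^2\le{\rm tr}\,Z-\sum c_i$. Hence $H:=\pi^{-d}\cJ(\det\p)\psi$ is invariant, is supported in ${\mathcal C}$, and satisfies $|H|\le C\de^{-d}\|f\|_{C^0}$ on $\cK_\rho$.

By Lemma \ref{Lem:inverse} we have $\psi=\cJ H$. For $z\in\cK_\rho$, the interlacing region meets the support of $H$ only in the box $c_i\le\ka_i<z_i$. This box consists of interlacing points, since $c_i>a_{i+1}\ge z_{i+1}$. On it we have $\prod_{i,l}|z_i-\ka_l|=q_1\cdots q_d$. Lemma \ref{Lem:rank-one} and Fubini's theorem give
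\[
\int_{F_\rho}f(s)\,\psi(z(s))\,V\,ds=\int_{\cK_\rho}H(\ka)\prod_{j<l}(\ka_j-\ka_l)\;\mu(\ka)\,\cR_f(\ka)\,d\ka .
\]
Since $V$ is bounded from above and below on $F_\rho$, the theorem follows from \eqref{e:psi}.
\finishproof

\section{Non-degeneracy of the frequency map}\label{sec:frequencies}

Let $I_i:=(\ka_i,a_i)$ for $i\le d$, and $I_n:=(0,a_n)$. The actions are
\[
S_i(\ka):=\int_{\{q_i>0\}}\sqrt{q_i}\,ds_i=\int_{I_i}\Big|\frac{P_\ka}{A}\Big|^{1/2}dz\quad(i\le d),\qquad
S_n(\ka):=\int_0^N\sqrt{q_n}\,dr=\frac12\int_{I_n}\Big|\frac{P_\ka}{A}\Big|^{1/2}dz .
\]
The substitution $z=a_i-(a_i-\ka_i)u$ shows that they are analytic on $\cK$, including the faces $\ka_i=a_i$.

Variations of $\ka$ correspond bijectively to variations $Q$ of $P_\ka$ in the space ${\mathcal P}$ of polynomials of degree at most $d-1$. The corresponding variation of $S_i$ is
\[
\ell_i(Q)=\frac{(-1)^{i-1}}2\int Q(\varphi_i)\,q_i^{-1/2}\,d\te_i=C_i\int_{I_i}\frac{Q\,dz}{\sqrt{|AP_\ka|}}\,,
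\]
with constants $C_i\ne0$. If $\ka_i=a_i$, then $\ell_i(Q)$ is a non-zero multiple of $Q(a_i)$. If $\ell_1(Q)=\dots=\ell_d(Q)=0$, then $Q$ has a zero in each of the $d$ disjoint intervals $[\ka_i,a_i]$, and so $Q=0$. Thus $\ka\mapsto(S_1,\dots,S_d)$ has an invertible differential everywhere on $\cK$. We define the analytic {\em frequency map} $\alpha=(\alpha_1,\dots,\alpha_d)$ by
\begin{equation}\label{e:alpha}
dS_n=-\sum_{i=1}^d\alpha_i\,dS_i .
\end{equation}
For $Q\in{\mathcal P}$ we have $\sum_{i=1}^n(-1)^{i-1}V_i\,Q(\varphi_i)=0$. Integrating against $\prod_j q_j^{-1/2}d\te_j$, we get $\sum\omega_i\ell_i=0$ with all $\omega_i>0$. Hence $\alpha_i=\omega_i/\omega_n>0$.

\begin{Theorem}\label{Th:frequencies}
The functions $1,\alpha_1,\dots,\alpha_d$ are linearly independent on $\cK$.
\end{Theorem}
{\em Proof.} Suppose that $\sum_{i\le d}p_i\alpha_i+p_n\equiv0$ with real $p_i$. For $\ka$ in the interior of $\cK$, define $Q_\ka\in{\mathcal P}$ by $\ell_i(Q_\ka)=p_i$, $i\le d$. By \eqref{e:alpha} we also have $\ell_n(Q_\ka)=p_n$. It suffices to prove that $Q_\ka=0$. We first show that
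\begin{equation}\label{e:two-zeros}
\int_0^{a_n}\frac{Q_\ka\,dz}{\sqrt{|AP_\ka|}}=0,\qquad\int_{a_n}^{\ka_d}\frac{Q_\ka\,dz}{\sqrt{|AP_\ka|}}=0 .
\end{equation}

Fix $\ka_1,\dots,\ka_{d-1}$. Let $\zeta=\ka_d$ move from $(a_n,a_d)$ through the upper half ${\mathcal U}$ of a thin convex complex neighborhood of $[0,a_d]$. The functionals $\ell_1,\dots,\ell_d$ continue holomorphically to ${\mathcal U}$ and then to a full disc around $\zeta=0$. For $i<d$ this is clear. For $i=d$ one integrates from $\zeta$ to $a_d$ along a path passing above $a_n$, and uses that $A$ is analytic and $A(0)\neq0$. By Cramer's rule, $Q_\ka$ continues meromorphically to the same set.

Up to a constant factor, $\ell_n(Q_\ka)$ is the integral over $[0,a_n]$ of
\[
\varpi=\frac{Q_\ka(z)\,h(z)\,dz}{\sqrt{(a_n-z)(\zeta-z)}}\,,
\]
where $h$ is holomorphic near $[0,a_d)$, positive on $[0,a_d)$, and independent of $\zeta$. For $\zeta\in{\mathcal U}$, Cauchy's theorem in the triangle with vertices $0,a_n,\zeta$ gives
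\[
{\rm const}=\int_0^{a_n}\varpi=\int_0^\zeta\varpi-\int_{a_n}^\zeta\varpi .
\]
The substitution $z=a_n+u(\zeta-a_n)$ shows that the last integral is meromorphic near $\zeta=0$. The substitution $z=u\zeta$ shows that $\int_0^\zeta\varpi$ is $\zeta^{1/2}$ times a function meromorphic near $0$. The identity therefore forces $\int_0^\zeta\varpi\equiv0$, first near $0$ and then in ${\mathcal U}$. Let $\zeta$ return to $(a_n,a_d)$. There $Q_\ka$ is real, so $\varpi$ is real on $(0,a_n)$ and imaginary on $(a_n,\zeta)$. This proves \eqref{e:two-zeros}.

We finish by counting zeros, as is usual in the study of equilibrium measures of several intervals (cf.\ \cite{DR}). Let $l<d$. Consider the $d+1$ disjoint intervals $I_i$ $(i\le d,\ i\ne l)$, $(0,a_n)$ and $(a_n,\ka_d)$. Their endpoints do not depend on $\ka_l$, and their closures do not contain $\ka_l$. The integral of $Q_\ka|AP_\ka|^{-1/2}$ over each of them is constant. Differentiating in $\ka_l$, we see that
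\[
\frac{\tilde Q}{(z-\ka_l)\sqrt{|AP_\ka|}}\,,\qquad\mbox{where}\quad\tilde Q:=(z-\ka_l)\,\p_{\ka_l}Q_\ka+\tfrac12Q_\ka,
\]
has integral zero over each of them. So $\tilde Q$ has $d+1$ zeros and degree at most $d$. Hence $\tilde Q=0$ and $Q_\ka(\ka_l)=2\tilde Q(\ka_l)=0$. Thus $Q_\ka$ vanishes at $\ka_1,\dots,\ka_{d-1}$ and, by \eqref{e:two-zeros}, at a point of $(0,a_n)$. Its degree is at most $d-1$, so $Q_\ka=0$.
\finishproof

On a compact set, the normalized linear combinations of linearly independent analytic functions satisfy a uniform power bound for the measure of their sublevel sets (see \cite[Proposition 3.4]{KM}). Thus for each $\rho$ there are $C>0$ and $a\in(0,1]$ such that
\begin{equation}\label{e:sublevel}
{\rm meas}\,\{\ka\in\cK_\rho:\ |p\cdot\alpha(\ka)-l|\le\gamma\}\le C\gamma^a
\end{equation}
for all $(p,l)\in\Z^{d+1}\setminus\{0\}$ and all $\gamma>0$.

\section{Quasi-modes}\label{sec:quasimodes}

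In this section we consider a deformation satisfying (H). Condition (S) is not used. Fix $\rho<\rho'<1$ and put $F':=F_{\rho'}$. Given a large parameter $k_0$, set
\[
\sigma:=\frac a{20(2d+3)}\le\frac1{100}\,,\qquad\de:=k_0^{-\sigma},\qquad R:=k_0^{\sigma},\qquad\gamma:=k_0^{-1/20}.
\]
Note that $R^d\le k_0^{1/40}$. The frequency $k$ will always satisfy $k=k_0+O(1)$. Constants may depend on $\rho$, $\rho'$ and the deformation, but not on $k_0$, $\ka$, $t$, or the parameters $\ep$, $\eta$, $\tau$ introduced below.

Let $\cG(k_0)$ be the set of $\ka\in\cK_\rho$ such that
\begin{equation}\label{e:good}
\dist(\ka,\p\cK_\rho)\ge\de,\qquad\dist(2p\cdot\alpha(\ka),\Z)\ge\gamma\quad\mbox{for all }p\in\Z^d,\ 0<|p|\le R^2 .
\end{equation}
By \eqref{e:sublevel},
\begin{equation}\label{e:bad}
{\rm meas}\,(\cK_\rho\setminus\cG(k_0))\le C(\de+R^{2d+2}\gamma^a)\le Ck_0^{-\sigma}.
\end{equation}

\subsection{Separated solutions}
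Let $Q\in{\mathcal P}$, $i\le d$ and $m_i\in\N=\{0,1,\dots\}$. Consider the operator
\[
-\p_{s_i}^2-(-1)^{i-1}\big(k^2\varphi_i^d+Q(\varphi_i)\big)\qquad\mbox{on }[-\rho'w_i,\rho'w_i]
\]
with Dirichlet conditions. Denote by $E_{i,m_i}(k,Q)$ the eigenvalue whose eigenfunction has $m_i$ interior zeros.

With the coefficients of $Q$ as spectral parameters, these $d$ problems form a multiparameter Sturm--Liouville system. Its determinant $\det((-1)^{i-1}\varphi_i^l)=\pm V$ does not vanish on $F'$, that is, the system is right definite. Klein's oscillation theorem and the expansion theorem for such systems (see \cite{Vo}) state the following. {\em For each $m\in\N^d$ there is exactly one $Q_m=Q_m(k)\in{\mathcal P}$ with $E_{i,m_i}(k,Q_m)=0$ for all $i\le d$. The normalized products $\Phi_m(s)=y_1(s_1)\cdots y_d(s_d)$ of the corresponding real eigenfunctions form an orthonormal basis of $L^2(F',V\,ds)$.}

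Fix a norm on ${\mathcal P}$.

\begin{Lemma}\label{Lem:definite}
We have $|Q_m(k)-Q|\le C\max_i|E_{i,m_i}(k,Q)|$ for any $Q\in{\mathcal P}$. In particular, $|Q_m(k)-Q_m(k')|\le C|k^2-k'^2|$.
\end{Lemma}
{\em Proof.} The $d$ compact intervals $J_i=[\varphi_i(\rho'w_i),a_i]$ are disjoint, and a non-zero element of ${\mathcal P}$ has at most $d-1$ zeros. By compactness, $\max_i\min_{J_i}|\tilde Q|\ge c|\tilde Q|$ for all $\tilde Q\in{\mathcal P}$. So for some $i$ the function $(Q_m-Q)(\varphi_i)$ has constant sign and modulus at least $c|Q_m-Q|$. The min-max principle gives $|E_{i,m_i}(k,Q)|\ge c|Q_m-Q|$. For the second claim take $Q=Q_m(k')$.
\finishproof

If $k^2z^d+Q_m(k)=k^2P_\ka$ with $\ka\in\cK$, we write $\ka=\ka(m,k)$. The next lemma is proved in the Appendix. A function of $s$ alone is regarded as the same function on both faces.

\begin{Lemma}\label{Lem:WKB}
Let $\ka\in\cK_\rho$, $\dist(\ka,\p\cK_\rho)\ge\de/2$, and $\phi\in C^1(F')$.
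\begin{itemize}
\item[(a)] If $kS_i(\ka)=\pi(m_i+\frac12)$, then $E_{i,m_i}\big(k,k^2(P_\ka-z^d)\big)=O(\de^{-1})$.
\item[(b)] If $\ka=\ka(m,k)$, then $kS_i(\ka)=\pi(m_i+\frac12)+O((k\de)^{-1})$ for $i\le d$. Moreover,
\[
\int_{F'}\phi\,\Phi_m^2\,V\,ds=\cR_\phi(\ka')+O(k^{-1/10})\|\phi\|_{C^1}\qquad\mbox{whenever }\ka'=\ka+O(1/k).
\]
\item[(c)] If $\ka=\ka(m,k)$, then $\Phi_m$ and $\nabla\Phi_m$ are $O(k^{-\infty})$ at the points where $\varphi_i(s_i)\le\ka_i-\de/4$ for some $i$.
\end{itemize}
\end{Lemma}

We turn to the variable $r$. Let $j=(m,\pm)$, $\ka=\ka(m,k)$ and $Q_j:=Q_m$. Let $Y_j$ be the even $(+)$ or odd $(-)$ solution of $Y''+k^2q_n(r;\ka)Y=0$. Put $b(r)=k\sqrt{q_n}$ and write $Y=\varrho\cos\Theta$, $Y'=-b\varrho\sin\Theta$. Here $\Theta(0)=0$ or $-\pi/2$ respectively, and we normalize $\varrho(N)=1$. Then
\[
\Theta'=b-\frac{b'}b\sin\Theta\cos\Theta,\qquad(\log\varrho)'=-\frac{b'}{b}\sin^2\Theta,
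\]
and $b'/b$ does not depend on $k$. Hence $\varrho$ is bounded from above and below. An integration by parts and Gronwall's inequality give
\begin{equation}\label{e:Pruefer}
\Theta(N)=\Theta(0)+kS_n(\ka)+O(1/k),\qquad\p_k\Theta(N)=O(1),\qquad\p_\ka\Theta(N)=O(k).
\end{equation}
Set $b_j:=b(N)$, which is of order $k$. Define the phase $\Psi_j$ and the function $u_j$ by
\[
\begin{array}{lll}
\Psi_j:=\Theta(N)-\pi/2,\quad&u_j:=2^{-1/2}\,\Phi_mY_j\quad&\mbox{in the Dirichlet case},\\
\Psi_j:=\Theta(N),&u_j:=2^{-1/2}\,b_j^{-1}\Phi_mY_j\quad&\mbox{in the Robin case}.
\end{array}
\]
By \eqref{e:separation}, $(\Delta-k^2)u_j=0$. The pairs $\Phi_j:=2^{-1/2}(\Phi_m,\pm\Phi_m)$, where $j$ runs over all of $\N^d\times\{\pm\}$, form an orthonormal basis of $L^2(V\,ds)$ on the two copies of $F'$.

\subsection{Choice of the frequency}

\begin{Lemma}\label{Lem:tuning}
Let $\eta\in(0,1]$ and let $k_0$ be large enough, depending on $\eta$. For any $\ka^*\in\cG(k_0)$ and $\tau\in\R$ there are $k=k_0+O(1)$ and $j_0=(m,+)$ such that
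\[
\ka(m,k)=\ka^*+O(1/k),\qquad\Psi_{j_0}\in\tau+\pi\Z+O(\eta/k),\qquad\dist(k^2,\Spec\Delta_t)\ge k^{-2\beta}\quad\mbox{for all }t .
\]
\end{Lemma}
{\em Proof.} Choose $m$ with $|k_0S_i(\ka^*)-\pi(m_i+\frac12)|\le\pi$ for $i\le d$. Let $k\in[k_0,k_0+C_1]$, where $C_1$ is a constant to be fixed. By the inverse function theorem, the system $kS_i(\ka)=\pi(m_i+\frac12)$, $i\le d$, has a solution $\ka^0(k)=\ka^*+O(1/k)$. Lemmas \ref{Lem:WKB}(a) and \ref{Lem:definite} show that $\ka(m,k)=\ka^0(k)+O(k^{-2}\de^{-1})$. By \eqref{e:Pruefer},
\[
\Psi_{j_0}(k)=kS_n(\ka^0(k))+{\rm const}+O((k\de)^{-1}).
\]
By \eqref{e:alpha}, the first term has the derivative $S_n+\sum\alpha_iS_i\ge S_n\ge c>0$. So $\Psi_{j_0}$ increases by more than $\pi$ on $[k_0,k_0+C_1-1]$ if $C_1$ is large.

Lemma \ref{Lem:definite} shows that $\ka(m,k)$ is Lipschitz in $k$ with constant $O(1/k)$. By \eqref{e:Pruefer}, $\Psi_{j_0}$ is Lipschitz with constant $O(1)$. Hence it takes a value in $\tau+\pi\Z$ at some $k_1$. By (H) we can choose $k^2\in[k_1^2,k_1^2+\eta]$ at the required distance from all the spectra. Then $|k-k_1|\le\eta/k_0$.
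\finishproof

With $k$ and $j_0$ so chosen, define the block of neighboring indices
\[
\cB:=\{j\in\N^d\times\{\pm\}:\ |Q_j-Q_{j_0}|\le kR\}.
\]

\begin{Lemma}\label{Lem:block}
Suppose that $\tau=O(k^{-1/2})$. Then $\#\cB\le CR^d$, and $|\sin\Psi_j|\ge c\gamma$ for all $j\in\cB\setminus\{j_0\}$.
\end{Lemma}
{\em Proof.} Let $j=(m',\pm)\in\cB$. Then $\ka(m',k)$ is defined and equals $\ka^*+O(R/k)$, so Lemma \ref{Lem:WKB}(b) applies to it. It shows that $p:=m'-m=O(R)$, which bounds $\#\cB$. Together with \eqref{e:alpha}, \eqref{e:Pruefer} and Taylor's formula it gives
\[
\Psi_j-\Psi_{j_0}=-\pi\,p\cdot\alpha(\ka^*)-\vartheta+O\big(R^2/k+(k\de)^{-1}\big),
\]
where $\vartheta=0$ or $\pi/2$ according to the sign in $j$. The error term and $\sin\Psi_{j_0}$ are $o(\gamma)$. If $p\ne0$ the claim follows from \eqref{e:good}. If $p=0$, then $\vartheta=\pi/2$.
\finishproof

\subsection{The deformed boundary problem}
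By $(A_3)$, the gradient lines of $|r|$ define a $G$-invariant collar of $\Gamma$. In $U$ they are the lines $s={\rm const}$. Hence there is $T>0$, {\em independent of} $\rho$, such that for $t\in[0,T]$ the boundary of $X_t$ is a graph in this collar:
\[
\Gamma_t=\{|r|=N+f_t\},\qquad f_t\in C^\infty(\Gamma),\qquad f_0=0,\qquad|f_t|\le(N'-N)/2 .
\]
The map $t\mapsto f_t$ is continuous in $C^\infty(\Gamma)$. In the Robin case let $\tilde K_t:=\Pi_n\,|d(|r|-f_t)|_g\,K_t$, regarded as a function of $s$ on each face. In the Dirichlet case put $\tilde K_t:=0$.

Fix an integer $L$ with $\sigma L\ge2\beta+4$ and put $M:=2L+2$. Define
\begin{equation}\label{e:zeta}
\zeta_t(\ka):=b_\ka\,\cR_{f_t}(\ka)-b_\ka^{-1}\,\cR_{\tilde K_t}(\ka),\qquad b_\ka:=k_0\sqrt{q_n(N;\ka)} .
\end{equation}
The next proposition contains all the information that we take from the spectrum.

\begin{Prop}\label{Prop:key}
Let $\eta\in(0,1]$ and let $k_0$ be large enough, depending on $\eta$. Let $t_1\in[0,T]$ and suppose that
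\[
\ep:=\sup_{t\le t_1}\|f_t\|_{C^M(F_\rho)}\le k_0^{-3/2}.
\]
Put $e:=k_0\ep+k_0^{-1}$. Then
\[
|\zeta_{t_1}(\ka)-\zeta_0(\ka)|\le C\big(e\,k_0^{-1/10}+\eta/k_0\big)\qquad\mbox{for all }\ka\in\cG(k_0).
\]
\end{Prop}
{\em Proof.} Fix $\ka^*\in\cG(k_0)$. We have $e\le2k_0^{-1/2}$ and $\zeta_t=O(e)$ for $t\le t_1$. Choose $k$ and $j_0$ by Lemma \ref{Lem:tuning} with
\begin{equation}\label{e:tau}
\tau:=-\tfrac12\big(\zeta_0(\ka^*)+\zeta_{t_1}(\ka^*)\big).
\end{equation}
They will stay fixed while $t$ runs over $[0,t_1]$.

\vspace{2mm}\noindent{\sc Step 1: the boundary operator.}
Apply a fixed linear extension operator to $f_t|_{F_\rho}$. This gives a function of size $O(\ep)$ in $C^M(F')$, compactly supported in the interior of $F'$. Multiply $\tilde K_t$ by a fixed cut-off which equals $1$ on $F_\rho$ and has compact support in the interior of $F'$. We denote the resulting functions by $f$ and $\tilde K$. They depend continuously on $t$ in $C^M$. On each face define
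\[
B_tu:=-u\quad\mbox{(Dirichlet)},\qquad
B_tu:=-\p_{|r|}u+\sum_{i\le d}\frac{\Pi_n}{\Pi_i}\,\p_{s_i}f\,\p_{s_i}u-\tilde Ku\quad\mbox{(Robin)},
\]
the right-hand sides being evaluated at $|r|=N+f(s)$. Over $F_\rho$, this is the boundary operator of $\Delta_t$ times a factor whose modulus is bounded from above and below.

We say that an operator $\sum_\nu w_\nu(s)(k^{-1}\p_s)^\nu$ has {\em size} $e$ if its coefficients are $O(e)$ in $C^{M-1}$. For $j\in\cB$ the function $v\mapsto Y_j(N+v/k)$ has uniformly bounded derivatives of all orders. Taylor's formula in $v=kf$, together with $\ep\le e^2$, gives for both boundary conditions
\begin{equation}\label{e:W}
B_tu_j=\sin\Psi_j\,\Phi_j+W_j\Phi_j,\qquad W_j=\cos\Psi_j\,\big(b_jf-b_j^{-1}\tilde K\big)+W_j' .
\end{equation}
Here $W_j$ and $W'_j$ act on each face separately. They have order at most one, their coefficients have compact support in the interior of $F'$, and their sizes are $e$ and $e^2$ respectively.

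\vspace{2mm}\noindent{\sc Step 2: decay of the matrix elements.}
Write the Lagrange polynomials with nodes $\varphi_1,\dots,\varphi_d$ as
\[
\prod_{j\le d,\ j\ne i}\frac{z-\varphi_j}{\varphi_i-\varphi_j}=\sum_{l=0}^{d-1}\lambda_{il}(s)\,z^l,\qquad\mbox{and put}\qquad
D_l:=\sum_{i\le d}\lambda_{il}\big((-1)^i\p_{s_i}^2-k^2\varphi_i^d\big).
\]
The separated equations show that $D_l\Phi_m=Q_{m,l}\Phi_m$, where $Q_{m,l}$ is the coefficient of $z^l$ in $Q_m$. Since $V\lambda_{il}$ does not depend on $s_i$, the operator $D_l$ is formally symmetric in $L^2(V\,ds)$. Moreover,
\[
k^{-L}(D_l-Q_{j,l})^L\,W_j\Phi_j=k^{-L}({\rm ad}\,D_l)^L(W_j)\,\Phi_j .
\]
Now $k^{-2}D_l$ is a second order operator in $k^{-1}\p_s$ with smooth coefficients independent of $k$. Each application of $k^{-1}{\rm ad}\,D_l$ therefore raises the order by at most one and costs at most two derivatives of the coefficients, with no loss in $k$. For $j\in\cB$, the separated equations give $\|(k^{-1}\p_s)^\nu\Phi_j\|\le C_\nu$. So the right-hand side is $O(e)$ in $L^2$.

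Let $i$ now run over all indices in $\N^d\times\{\pm\}$, and put $W_{ij}:=\langle W_j\Phi_j,\Phi_i\rangle$. Parseval's identity yields
\[
\sum_i\big(1+|Q_i-Q_j|/k\big)^{2L}\,|W_{ij}|^2\le Ce^2,\qquad j\in\cB .
\]
Introduce the norm $\|c\|_*^2:=\sum_i(1+|Q_i-Q_{j_0}|/k)^{2L}|c_i|^2$. The triangle and Cauchy--Schwarz inequalities and Lemma \ref{Lem:block} give
\begin{equation}\label{e:Wnorm}
\|Wc\|_*\le CeR^{d/2}\|c\|_*\qquad\mbox{for any $c$ supported in }\cB .
\end{equation}

\vspace{2mm}\noindent{\sc Step 3: reduction to one equation.}
We look for a real vector $c=c(t)$ supported in $\cB$ such that
\[
c_{j_0}=1,\qquad\sin\Psi_i\,c_i+(Wc)_i=0\quad\mbox{for }i\in\cB\setminus\{j_0\}.
\]
Since $eR^{d/2}/\gamma=o(1)$, Lemma \ref{Lem:block} and \eqref{e:Wnorm} show that there is a unique solution. It is continuous in $t$, and its part $c'$ supported off $j_0$ satisfies $\|c'\|_*\le CeR^{d/2}/\gamma$. Put
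\[
u:=\sum_{j\in\cB}c_ju_j,\qquad h(t):=\sin\Psi_{j_0}+(Wc)_{j_0}.
\]
The components of $B_tu$ with indices outside $\cB$ are controlled by \eqref{e:Wnorm}, so
\begin{equation}\label{e:residual}
\|B_tu-h(t)\Phi_{j_0}\|_{L^2}\le CR^{-L}.
\end{equation}
The function $h$ is real and continuous. The contribution of $c'$ to it is $O(e^2R^d/\gamma)=O(ek_0^{-2/5})$. We compute $W_{j_0j_0}$ from \eqref{e:W} and Lemma \ref{Lem:WKB}(b), and we use $\tan\Psi_{j_0}=\tau+O(e^3+\eta/k_0)$. The result is
\begin{equation}\label{e:h}
\frac{h(t)}{\cos\Psi_{j_0}}=\tau+\zeta_t(\ka^*)+O\big(e\,k_0^{-1/10}+\eta/k_0\big).
\end{equation}

\vspace{2mm}\noindent{\sc Step 4: the function $h$ has no zeros.}
Suppose that $h(t)=0$. Take a cut-off $\chi(s)$ with derivatives of order $l$ of size $O(\de^{-l})$, supported in $F_\rho$, and equal to $1$ where $\varphi_i\ge c_i+\de/4$ for all $i\le d$. (Here $c_i$ are the constants defining $\cK_\rho$.) Then $v:=\chi u$, extended by zero, is a smooth function on $X_t$. Its support meets $\Gamma_t$ only over $F_\rho$, where $B_t$ is the true boundary operator. Let ${\sf B}_tv$ stand for $v|_{\Gamma_t}$, or for $\p v/\p n_g-K_tv$. Lemma \ref{Lem:WKB}(c) and \eqref{e:residual} give
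\[
\|(\Delta-k^2)v\|_{L^2(X_t)}=O(k^{-\infty}),\qquad\|{\sf B}_tv\|_{L^2(\Gamma_t)}\le CR^{-L}\le Ck^{-2\beta-4}.
\]
The norms of the $u_j$, $j\in\cB$, are comparable to each other and at least $c/k$, and $\sum|c_j'|=o(1)$. Hence $\|v\|_{L^2(X_t)}\ge c/k$.

We conclude as in \cite{MP}. Fix $C_0$ with $\Delta_t+C_0\ge1$ for all $t$. Let $w$ solve $(\Delta+C_0)w=0$ in $X_t$ with ${\sf B}_tw={\sf B}_tv$. By $H^2$-regularity and duality, $\|w\|_{L^2(X_t)}\le C\|{\sf B}_tv\|_{L^2(\Gamma_t)}$, uniformly in $t$. The function $v-w$ belongs to the domain of $\Delta_t$. It satisfies
\[
\|v-w\|\ge c/k,\qquad\|(\Delta_t-k^2)(v-w)\|\le Ck^{-2\beta-2}.
\]
Thus $\dist(k^2,\Spec\Delta_t)\le Ck^{-2\beta-1}$, which contradicts the choice of $k$.

It follows that $h(0)$ and $h(t_1)$ have the same sign. By \eqref{e:tau}, the main terms in \eqref{e:h} at $t=t_1$ and at $t=0$ are $\pm\frac12(\zeta_{t_1}(\ka^*)-\zeta_0(\ka^*))$. They are opposite, so they must be bounded by the error term.
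\finishproof

\section{Proof of Theorems \ref{Th:ellipsoid}, \ref{Th:main} and \ref{Th:Robin}}\label{sec:proofs}

We keep the notation of Sect.~\ref{sec:quasimodes} and begin with an estimate that requires no symmetry.

\begin{Prop}\label{Prop:sym}
Suppose that the deformation satisfies {\rm (H)}. For each $\rho\in(0,1)$ there are $M\in\N$ and $c,C,\ep_1>0$ with the following property. If $t\in[0,T]$ and $\ep(t):=\sup_{t'\le t}\|f_{t'}\|_{C^M(F_\rho)}\le\ep_1$, then
\[
\|f_t^G\|_{L^2(F_\rho)}\le C\,\ep(t)^{1+c}.
\]
\end{Prop}
{\em Proof.} We may assume that $\ep=\ep(t)>0$. Apply Proposition \ref{Prop:key} with $t_1=t$, $\eta=1$ and $k_0=\ep^{-2/3}$. Then $e\le2k_0\ep$, and the Robin terms in \eqref{e:zeta} are $O(k_0^{-1})=O(k_0^{1/2}\ep)$. Since $f_0=0$, we get $|\cR_{f_t}|\le C\ep k_0^{-1/10}$ on $\cG(k_0)$. On the rest of $\cK_\rho$ we have $|\cR_{f_t}|\le\ep$. By \eqref{e:bad},
\[
\|\cR_{f_t}\|_{L^1(\cK_\rho)}\le C\ep k_0^{-\sigma}=C\ep^{1+2\sigma/3}.
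\]
Now apply Theorem \ref{Th:Radon} to $f_t^G$, with $\ep^{\sigma/(3d)}$ in place of $\de$. The claim follows with $c=\sigma/(12d)$.
\finishproof

\noindent{\em Proof of Theorem \ref{Th:main}.}
Let $t\in[0,T]$. By (S), the values of $f_t$ on an orbit of $G$ are either all non-negative or all non-positive. Hence $|f_t|\le2^n|f_t^G|$.

Fix $\rho$, and let $M$, $c$, $\ep_1$ and $\ep(t)$ be as in Proposition \ref{Prop:sym}. Choose $\vartheta>0$ with $(1+c)(1-\vartheta)\ge1+c/2$. For $M'$ large enough we have the interpolation inequality
\[
\|f\|_{C^M(F_\rho)}\le C\|f\|_{L^2(F_\rho)}^{1-\vartheta}\,\|f\|_{C^{M'}(F_\rho)}^{\vartheta}.
\]
The norms $\|f_t\|_{C^{M'}(F_\rho)}$ are bounded on $[0,T]$. Applying Proposition \ref{Prop:sym} at all times $t'\le t$, we obtain
\[
\ep(t)\le C\,\ep(t)^{1+c/2}\qquad\mbox{whenever }\ep(t)\le\ep_1 .
\]
So there is $\ep_0>0$ such that $\ep(t)$ takes no value in $(0,\ep_0)$. But $\ep(t)$ is continuous and $\ep(0)=0$. Hence $f_t=0$ on $F_\rho$ for all $t\in[0,T]$.

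The number $T$ does not depend on $\rho$. Letting $\rho\to1$ and using $(A_2)$, we find that $X_t=X$ for $t\in[0,T]$. The argument can be restarted at any $t_0<1$ with $X_{t_0}=X$, because nothing was assumed about $K_0$. The set of $t$ such that $X_{t'}=X$ for all $t'\le t$ is therefore open in $[0,1]$. It is also closed, so it is all of $[0,1]$.
\finishproof

\noindent{\em Proof of Theorem \ref{Th:ellipsoid}.}
By Sect.~\ref{subsec:ellipsoid} the ellipsoid is an analytic L.B.T.\ of classical type. The deformation satisfies (S) and (H), so Theorem \ref{Th:main} applies.
\finishproof

\noindent{\em Proof of Theorem \ref{Th:Robin}.}
By Theorem \ref{Th:main} we may take $T=1$ and $f_t=0$. Then $\tilde K_t=\Pi_n^{1/2}K_t$. Proposition \ref{Prop:key} with $\ep=0$, together with \eqref{e:bad}, gives
\[
\|\cR_{\tilde K_t-\tilde K_0}\|_{L^1(\cK_\rho)}\le C(k_0^{-\sigma}+\eta)
\]
for all large $k_0$. Let $k_0\to\infty$ and then $\eta\to0$. Theorem \ref{Th:Radon} shows that $(\tilde K_t-\tilde K_0)^G=0$ on every $F_\rho$. Since $\Pi_n$ is positive and $G$-invariant, $K_t^G=K_0^G$.

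For the second assertion we use Ambarzumian's variational argument \cite{Am}. Let $K_0$ be $G$-invariant and let $u$ be the ground state of $\Delta_0$. It is $G$-invariant, and by Hopf's lemma it is positive up to the boundary. Hence $\int_\Gamma(K_t-K_0)u^2=0$. So the quadratic forms $\int_X|\nabla u|^2+\int_\Gamma Ku^2$ for $K=K_t$ and $K=K_0$ agree at $u$. The lowest eigenvalues of $\Delta_t$ and $\Delta_0$ agree too. Thus $u$ is also the ground state of $\Delta_t$, and it satisfies both boundary conditions. This gives $(K_t-K_0)u=0$ on $\Gamma$, and so $K_t=K_0$.
\finishproof

\section{Appendix: One-dimensional asymptotics}

We deduce Lemma \ref{Lem:WKB} from the classical Airy approximation at a simple turning point \cite[Chapters 11 and 13]{Ol}, which we use in the following form.

Fix $c>0$. Let $\hat q$ range over a bounded subset of $C^\infty([-1-c,1+c])$ consisting of even functions with $\hat q(u)/(1-u^2)\ge c$. Let $y\not\equiv0$ be a real solution of $\hbar^2y''+\hat qy=0$, and put $J:=\hbar^{-1}\int_{-1}^1\sqrt{\hat q}\,du$. Then the following statements hold uniformly as $\hbar\to0$.
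\begin{itemize}
\item[(i)] The solution $y$ has $J/\pi+O(1)$ zeros.
\item[(ii)] Suppose that $y$ is even or odd, that $yy'\le0$ at $u=1+c$, and that $y$ has $m$ interior zeros. Then $J=\pi(m+\frac12)+O(\hbar)$. After multiplication by a constant,
\[
y(u)=\hat q^{-1/4}\Big(\cos\Big(\hbar^{-1}\!\int_u^1\sqrt{\hat q}-\frac\pi4\Big)+O(\hbar^{1/2})\Big)\qquad\mbox{for }0\le u\le1-\hbar^{1/3}.
\]
Furthermore, $y=O(|\hat q|^{-1/4})$ everywhere, and $y=O(\hbar^\infty)$ for $u\ge1+\hbar^{1/3}$.
\end{itemize}
In case (ii), the intervals $\big||u|-1\big|\le\hbar^{1/3}$ carry a mass $O(\hbar^{1/6})$ of $y^2du$. Away from them we square the formula for $y$ and integrate the oscillating term by parts. It follows that the probability measures proportional to $y^2du$ and to $\hat q^{-1/2}du|_{(-1,1)}$ differ by $O(\hbar^{1/6})\|\phi\|_{C^1}$ on a test function $\phi$.

\vspace{2mm}\noindent{\em Proof of Lemma \ref{Lem:WKB}.}
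Fix $i\le d$ and consider $y''+(k^2q_i+E)y=0$ with $E=O(k)$. Recall that $q_i$ is $\varphi_i-\ka_i$ times a positive even smooth function, and note that $E/k^2=o(\de)$. So $q_i+E/k^2$ has exactly two zeros $\pm s_*$. They are simple, $s_*<\rho w_i$, and $s_*^2$ is comparable to $a_i-\ka_i\ge\de/2$. Put
\[
u=s_i/s_*,\qquad\hat q=s_*^{-2}(q_i+E/k^2),\qquad\hbar=(ks_*^2)^{-1}=O((k\de)^{-1}).
\]
Since $\varphi_i$ is even with a non-degenerate maximum, $\hat q$ belongs to a family as above, with $(1+c)\rho<\rho'$. A Dirichlet eigenfunction is even or odd. For $s_i>s_*$ its modulus is convex and decreasing, so it satisfies the hypotheses of (ii), and its mass in $|u|\ge1+c$ is $O(k^{-\infty})$.

Here $J=J(E)=\int(k^2q_i+E)_+^{1/2}ds_i$. We have $J(0)=kS_i(\ka)$, and $J'(E)$ is comparable to $1/k$.

(a) Apply (i) at $E=\pm Ck$ with $C$ large. Sturm's oscillation theorem gives $E_{i,m_i}=O(k)$. Then (ii) gives $J(E_{i,m_i})=J(0)+O(\hbar)$. Hence $E_{i,m_i}=O(k\hbar)=O(\de^{-1})$.

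(b) The quantization rule is (ii) with $E=0$. Apply the estimate of the measures in each variable in turn, to the test functions $\phi V$ and $V$. This gives $\int\phi\,\Phi_m^2V\,ds=\cR_\phi(\ka)+O((k\de)^{-1/6})\|\phi\|_{C^1}$. The function $\hat q/(1-u^2)$ depends smoothly on $\ka$, and $\p_\ka s_*=O(\de^{-1/2})$. So replacing $\ka$ by $\ka'$ changes $\cR_\phi$ by $O(k^{-1}\de^{-1/2})\|\phi\|_{C^1}$. Both errors are $O(k^{-1/10})\|\phi\|_{C^1}$.

(c) Where $\varphi_i\le\ka_i-\de/8$ we have $q_i\le-c\de$. The part of the positive half-axis where $\ka_i-\de/4\le\varphi_i\le\ka_i-\de/8$ has length at least $c\de$. By comparison with an exponential, $|y_i|$ and $|y_i'|$ are $O(k^C\exp(-ck\de^{3/2}))\|y_i\|_{L^2}$ at its outer end, and they decrease beyond it. The other normalized factors of $\Phi_m$ and their derivatives are $O(k^C)$.
\finishproof

\begin{thebibliography}{99}

\bibitem{Am} {\sc V. Ambarzumian}: {\em \"Uber eine Frage der Eigenwerttheorie}, Z. Phys., {\bf 53} (1929), 690--695

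\bibitem{DKW} {\sc J. De Simoi, V. Kaloshin and Q. Wei}: {\em Dynamical spectral rigidity among $\Z_2$-symmetric strictly convex domains close to a circle}, Ann. of Math., {\bf 186} (2017), 277--314

\bibitem{DR} {\sc V. Dragovi\'c and M. Radnovi\'c}: {\em Periodic ellipsoidal billiard trajectories and extremal polynomials}, Comm. Math. Phys., {\bf 372} (2019), 183--211

\bibitem{FKS} {\sc C. Fierobe, V. Kaloshin and A. Sorrentino}: {\em A billiard table close to an ellipse is deformationally spectrally rigid among dihedrally symmetric domains}, arXiv:2511.20062

\bibitem{Ga} {\sc L. G\aa rding}: {\em The solution of Cauchy's problem for two totally hyperbolic linear differential equations by means of Riesz integrals}, Ann. of Math., {\bf 48} (1947), 785--826

\bibitem{HZ1} {\sc H. Hezari and S. Zelditch}: {\em Inverse spectral problem for analytic $(\Z/2\Z)^n$-symmetric domains in $\R^n$}, Geom. Funct. Anal., {\bf 20} (2010), 160--191

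\bibitem{HZ2} {\sc H. Hezari and S. Zelditch}: {\em $C^\infty$ spectral rigidity of the ellipse}, Anal. PDE, {\bf 5} (2012), 1105--1132

\bibitem{HZ3} {\sc H. Hezari and S. Zelditch}: {\em One can hear the shape of ellipses of small eccentricity}, Ann. of Math., {\bf 196} (2022), 1083--1134

\bibitem{KM} {\sc D. Kleinbock and G. Margulis}: {\em Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math., {\bf 148} (1998), 339--360

\bibitem{Ko} {\sc I. Koval}: {\em Local strong Birkhoff conjecture and local spectral uniqueness of almost every ellipse}, Invent. Math. (2026); arXiv:2111.12171

\bibitem{MP} {\sc C. Moler and L. Payne}: {\em Bounds for eigenvalues and eigenvectors of symmetric operators}, SIAM J. Numer. Anal., {\bf 5} (1968), 64--70

\bibitem{Mo} {\sc J. Moser}: {\em Geometry of quadrics and spectral theory}, The Chern Symposium 1979, Springer-Verlag, New York, 1980, 147--188

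\bibitem{Ol} {\sc F. Olver}: {\em Asymptotics and special functions}, Academic Press, New York, 1974

\bibitem{PT2} {\sc G. Popov and P. Topalov}: {\em Discrete analog of the projective equivalence and integrable billiard tables}, Ergod. Th. \& Dynam. Sys., {\bf 28} (2008), 1657--1684

\bibitem{PT} {\sc G. Popov and P. Topalov}: {\em On the integral geometry of Liouville billiard tables}, arXiv:0906.0451

\bibitem{PT3} {\sc G. Popov and P. Topalov}: {\em Invariants of isospectral deformations and spectral rigidity}, arXiv:0906.0449

\bibitem{PT4} {\sc G. Popov and P. Topalov}: {\em From KAM tori to isospectral invariants and spectral rigidity of billiard tables}, arXiv:1602.03155

\bibitem{SU} {\sc P. Stefanov and G. Uhlmann}: {\em Linearizing non-linear inverse problems and an application to inverse backscattering}, J. Funct. Anal., {\bf 256} (2009), 2842--2866

\bibitem{Vo} {\sc H. Volkmer}: {\em Multiparameter eigenvalue problems and expansion theorems}, Lecture Notes in Math. 1356, Springer-Verlag, Berlin, 1988

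\end{thebibliography}
\end{document}
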